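\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{construction}[proposition]{Construction}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathbb A}
\renewcommand{\O}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\fl}{\mathrm{fl}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
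\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}

\title{The Brauer--Manin Pairing over Local Fields\\ of Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Colliot-Th\'el\`ene's conjecture on the Brauer--Manin pairing over local fields of characteristic $p$, in a form that applies to every smooth projective variety and needs no regular model. The Brauer classes orthogonal to all zero-cycles are exactly the unramified ones, and every character of the Brauer group modulo unramified and constant classes is given by a zero-cycle of degree zero. Krishna--Majumder recently proved this for varieties with a simple normal crossings model. Our proof uses the fact that the Cartier operator contracts poles in de Rham--Witt cohomology, which remains true on singular models. We also show that the Albanese cokernel is always finite, and that the Albanese kernel can be an infinite group of finite exponent. The latter disproves a finiteness statement expected by Krishna--Majumder.
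\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Throughout, $k=\F((t))$ is a local field of characteristic $p>0$, and $R=\F[[t]]$.

\subsection{Statement of Main Results}

Let $X$ be a smooth projective geometrically integral variety over $k$, of dimension $d\geq 1$. Evaluating Brauer classes at closed points gives the Brauer--Manin pairing
\[
\CH_0(X)\times \Br(X)\to \Q/\Z,\qquad \langle x,\alpha\rangle=\inv_{k(x)}\alpha(x).
\]
Write $A_0(X)\subset\CH_0(X)$ for the subgroup of degree zero and $\Br_0(X)$ for the image of $\Br(k)$. For curves, the pairing is described by the following duality \cite{Lic,Sai}.

\begin{theorem}[Lichtenbaum, Saito]\label{thm:curves}
If $C$ is a smooth projective geometrically integral curve over a local field, then the pairing induces an isomorphism $A_0(C)\cong\Hom(\Br(C)/\Br_0(C),\Q/\Z)$.
\end{theorem}

In higher dimension the pairing can be degenerate on both sides. If $\cX$ is a regular proper flat model of $X$, then $\Br(\cX)$ is orthogonal to every zero-cycle, because the ring of integers of a local field has trivial Brauer group. Colliot-Th\'el\`ene conjectured that $\Br(\cX)$ is the whole right kernel, and that $A_0(X)$ surjects onto the dual of $\Br(X)/(\Br(\cX)+\Br_0(X))$; see \cite[Conjecture 1.4]{CT}, and \cite[Section 1.1]{KM} for the problem in characteristic $p$.

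Regular models are not known to exist in general, so we use a substitute for $\Br(\cX)$. Call a discrete valuation ring $\O$ of $k(X)$ \emph{divisorial} if it dominates $R$ and its residue field has transcendence degree $d$ over $\F$. Set
\[
\Br_\nr(X):=\{\alpha\in\Br(X): \alpha\in\Br(\O)\text{ for every divisorial }\O\},
\qquad
Q(X):=\frac{\Br(X)}{\Br_\nr(X)+\Br_0(X)}.
\]
Our first two theorems hold for every $X$ as above.

\begin{mainthm}\label{thmA}
A class in $\Br(X)$ vanishes at every closed point of $X$ if and only if it lies in $\Br_\nr(X)$.
\end{mainthm}

\begin{mainthm}\label{thmB}
There are finitely many smooth projective geometrically integral curves $C_1,\dots,C_r\subset X$ such that restriction $Q(X)\to\bigoplus_j\Br(C_j)/\Br_0(C_j)$ is injective. The map
\[
A_0(X)\to\Hom(Q(X),\Q/\Z)
\]
is surjective.
\end{mainthm}

Together they give the conjecture.

\begin{maincor}\label{corC}
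Suppose $\cX$ is any regular proper flat model of $X$ over $R$. Then the right kernel of the Brauer--Manin pairing is $\Br(\cX)$, and $A_0(X)$ surjects onto $\Hom(\Br(X)/(\Br(\cX)+\Br_0(X)),\Q/\Z)$.
\end{maincor}

\begin{remark}
Theorem \ref{thmA} also computes the index of $X$, the gcd of the degrees of its closed points. It is the order of the kernel of $\Br(k)\to\Br(X)/\Br_\nr(X)$.
\end{remark}

We next consider the Albanese map $\alb:A_0(X)\to\Alb_X(k)$, whose kernel we denote by $T(X)$. Over $p$-adic fields its cokernel is finite \cite{SaSu}. Colliot-Th\'el\`ene and Raskind--Spiess conjectured that over such fields $T(X)$ is the sum of a finite group and a divisible group \cite{CT,RS}. In characteristic $p$ the first statement survives and the second does not.

\begin{mainthm}\label{thmD}
For every $X$, the cokernel of $\alb:A_0(X)\to\Alb_X(k)$ is finite.
\end{mainthm}

\begin{mainthm}\label{thmE}
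Let $E$ be a supersingular elliptic curve over $\F_p$, and let $X=(E\times E)_k$. Then $T(X)$ has finite exponent, and the groups $T(X)/p$, $T(X)[p]$ and $Q(X)/p$ are infinite.
\end{mainthm}

\begin{remark}
Krishna--Majumder expected $Q(X)/n$ to be finite for every $n\geq1$ when $X$ has a simple normal crossings model \cite[Remarks 1.3(1)]{KM}. Theorem \ref{thmE} gives a counterexample with good reduction over every $k$.
\end{remark}

\subsection{Earlier Work}

Over $p$-adic fields, the analogue of Corollary \ref{corC} is due to Colliot-Th\'el\`ene--Saito \cite{CTS} away from $p$, and to Saito--Sato \cite{SS} in general. In that setting $\Br(X)[n]$ is finite for all $n$. In characteristic $p$ the group $\Br(X)[p]$ is typically infinite, even for curves, and wild ramification along the special fibre is unbounded.

The strongest earlier result in characteristic $p$ that we know is the recent theorem of Krishna--Majumder \cite[Theorem 1.1]{KM}. They prove Corollary \ref{corC} when $\cX$ is projective and its reduced special fibre is a simple normal crossings divisor. They too reduce to curves, by following the refined Swan conductor through hypersurface sections of the model. They also prove Theorem \ref{thmD}, with an exact formula for the cokernel, when $X$ has a smooth projective model with smooth Picard scheme \cite[Theorem 1.6]{KM}. We give no such formula. Our proofs do not use their results.

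Theorem \ref{thmA} is a local statement. Its proof is an elementary version of Kato's theory of the refined Swan conductor \cite{Kat}, in the spirit of the evaluation formulas of Bright--Newton \cite{BN}. The main new argument is the proof of Theorem \ref{thmB}.

\subsection{Idea of Proof of Theorem \ref{thmB}}

Theorem \ref{thmA} implies that the map in Theorem \ref{thmB} has dense image. To get surjectivity we look for one curve $C\subset X$ on which almost all of $Q(X)$ survives.

Brauer classes of order $p^n$ are computed by a two-term complex of de Rham--Witt sheaves, with differential $\varphi-\psi$. Here $\varphi$ is linear and injective, while $\psi$ is a Cartier operator and divides pole orders along $t=0$ by $p$. Classes without poles on a model of $X$ vanish at all closed points, however singular that model is. On classes with large poles, $\varphi$ dominates $\psi$. The same mechanism makes $D^{\psi=1}$ compact for an \'etale $(\varphi,\Gamma)$-module $D$ \cite{CC}.

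The cokernel of $\varphi$ embeds in the sheaf of \emph{absolute} $2$-forms. So it is enough to find a curve to which global $2$-forms restrict injectively. This is possible because $k$ is imperfect: a curve over $k$ has absolute cotangent bundle of rank two.

\subsection{Summary of Sections}

Section \ref{sec:prelim} recalls facts about zero-cycles and de Rham--Witt sheaves. Section \ref{sec:kernel} proves Theorem \ref{thmA}. In Section \ref{sec:curves} we construct the curves and prove Theorem \ref{thmB} and Corollary \ref{corC}. Section \ref{sec:alb} proves Theorems \ref{thmD} and \ref{thmE}.

\subsection*{Notation}
\addcontentsline{toc}{subsection}{Notation}

\begin{enumerate}
\item $N\subset\Br(X)$ is the group of classes that vanish at every closed point. It is the right kernel of the pairing.
\item For an abelian group $M$, we write $M[n]$, $M\{\ell\}$ and $M\{p'\}$ for its $n$-torsion, $\ell$-primary torsion and prime-to-$p$ torsion. We call $M$ \emph{Artinian} if its subgroups satisfy the descending chain condition. An $\ell$-primary group is Artinian if and only if its $\ell$-torsion is finite.
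\item Differentials and de Rham--Witt sheaves are taken over $\F_p$ unless a base is indicated. Since $\Omega^1_k=k\,dt$, the sheaf $\Omega^1_X$ is locally free of rank $d+1$.
\item A closed point of $X$ is \emph{separable} if its residue field is separable over $k$.
\item $\Br(T)=H^2_{\text{\'et}}(T,\G_m)$. \emph{Purity} is the theorem that, for $T$ regular, integral and Noetherian, $\Br(T)$ is the intersection in the Brauer group of the function field of the groups $\Br(\O_{T,x})$ with $x$ of codimension one \cite{Ces}.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Zero-Cycles and Curves}

The next two lemmas are standard; for the second compare \cite[Section 9]{GLL}.

\begin{lemma}\label{lem:bertini}
Suppose $d\geq2$. Given finitely many distinct separable closed points of $X$, each with at most one prescribed tangent direction, there is a smooth geometrically integral curve $C\subset X$ through these points with these tangents. It can be taken to be a complete intersection of ample divisors.
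\end{lemma}
\begin{proof}
The data define a finite subscheme $Z$ such that the fibres of $\Omega^1_{Z/k}$ have dimension at most one. By \cite[Theorem 7]{AK}, $Z$ lies in a smooth hypersurface section of any smooth projective variety of dimension at least two containing it. Apply this $d-1$ times. The resulting curve is geometrically connected because the divisors are ample.
\end{proof}

\begin{lemma}\label{lem:moving}
For any dense open $U\subset X$, the group $\CH_0(X)$ is generated by separable closed points of $U$.
\end{lemma}
\begin{proof}
Let $x$ be a closed point. A general complete intersection curve $\Gamma$ of large degree through $x$ is regular at $x$, is smooth away from $x$, and has only finitely many points outside $U$. On $\Gamma$, write $x$ as a difference of two very ample divisors. General members of these two linear systems are \'etale over $k$ and lie in $U$.
\end{proof}

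\subsection{de Rham--Witt Sheaves}\label{sec:dRW}

Fix $n\geq1$. Let $T$ be a Noetherian $\F_p$-scheme whose Frobenius is finite, and let $\sigma$ be the endomorphism of $W_n\O_T$ induced by Frobenius. Every scheme of finite type over $R$ or $k$ is of this kind.

\begin{construction}
Put
\[
A_T:=W_n\Omega^1_T,\qquad B_T:=W_n\Omega^1_T/dV^{n-1}\O_T,
\]
and let $\psi:A_T\to B_T$ be the projection. The kernel of $W_{n+1}\Omega^1_T\to W_n\Omega^1_T$ is $V^n\Omega^1_T+dV^n\O_T$, and $F$ maps it onto $dV^{n-1}\O_T$. Hence $F$ induces a map $\varphi:A_T\to B_T$.

We let $a\in W_n\O_T$ act on $B_T$ as multiplication by $\sigma(a)$. With this convention,
\begin{equation}\label{eq:semilinear}
\varphi(ax)=a\varphi(x),\qquad \psi(\sigma(a)x)=a\psi(x).
\end{equation}
Using Zariski cohomology, define a complex, functorial in $T$, by
\[
K(T):=\fib\big(\varphi-\psi:\RG(T,A_T)\to\RG(T,B_T)\big).
\]
The map $\dlog$ lands in the kernel of $\varphi-\psi$, and so gives a functorial map $\Pic(T)\to H^1K(T)$.
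\end{construction}

The scheme $W_nT$ is Noetherian and $\sigma$ is finite \cite[Appendix]{LZ}. Since $d$ is linear over the image of $\sigma^n$, the sheaves $A_T$ and $B_T$ are coherent on $W_nT$. If $T$ is proper over $R$, then $W_nT$ is proper over $W_n(R)$ (\emph{loc.\ cit.}). In that case the cohomology groups of $A_T$ and $B_T$ are finitely generated over $W_n(R)$, and inverting the Teichm\"uller element $[t]$ gives the cohomology of the generic fibre.

\begin{proposition}\label{prop:dRW}
If $T$ is regular, there are functorial exact sequences
\begin{gather}
0\to\Pic(T)/p^n\to H^1K(T)\to\Br(T)[p^n]\to0,\label{eq:kummer}\\
0\to A_T\xrightarrow{\ \varphi\ }B_T\xrightarrow{F^{n-1}d}\Omega^2_T.\label{eq:coker}
\end{gather}
\end{proposition}
\begin{proof}
For $T$ smooth over $\F_p$, the sequence of \'etale sheaves
\[
0\to\G_m/p^n\xrightarrow{\dlog}A_T\xrightarrow{\varphi-\psi}B_T\to0
\]
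is exact \cite[I.3.23, I.5.7]{Ill}, \cite[Section 1.4]{CTSS}. Moreover, $F:W_{n+1}\Omega^1_T\to W_n\Omega^1_T$ has kernel $V^n\Omega^1_T$ and image $\ker(F^{n-1}d)$ \cite[I.3.11, I.3.21]{Ill}. By Popescu's theorem and passage to filtered colimits, these statements hold for all regular $T$.

The displayed sequence identifies $K(T)$ with the \'etale cohomology of $\G_m/p^n$, which gives \eqref{eq:kummer}. If $Fx=dV^{n-1}y=FdV^ny$, then $x\in V^n\Omega^1_T+dV^n\O_T$. So $\varphi$ is injective, and \eqref{eq:coker} follows.
\end{proof}

For $n=1$ and $T$ regular, a global $1$-form $\omega$ defines a class in $H^1K(T)$, and hence a class $[\omega]\in\Br(T)[p]$. Exact forms and the forms $(a^p-a)\dlog b$ give zero. If $T$ is the spectrum of a field, every $p$-torsion class is of the form $[\omega]$. For a local field $L=\F'((s))$ we have, up to a universal sign, Schmid's formula \cite[XIV, Section 5]{Ser}
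\begin{equation}\label{eq:schmid}
\inv_L[\omega]=\tfrac1p\Tr_{\F'/\F_p}\Res\omega .
\end{equation}

\section{The Right Kernel}\label{sec:kernel}

In this section we prove Theorem \ref{thmA}, that is, $N=\Br_\nr(X)$.

\subsection{Unramified Classes Vanish at Closed Points}

Let $\alpha\in\Br_\nr(X)$, and let $x$ be a closed point with residue field $L$. By N\'eron's smoothening theorem \cite[3.1, Theorem 3]{BLR}, $X_L$ has a smooth model $\mathcal U$ over $\O_L$ to which the $L$-point $x$ extends.

The local ring of $\mathcal U$ at a generic point of its special fibre meets $k(X)$ in a divisorial valuation ring. So $\alpha_L$ is unramified at all codimension one points of $\mathcal U$. By purity $\alpha_L\in\Br(\mathcal U)$, and hence $\alpha(x)$ comes from $\Br(\O_L)=0$.

\subsection{Ramified Classes Are Detected by Arcs}

Conversely, let $\alpha\in N$, and let $\O$ be divisorial with residue field $\kappa$. Then $\O$ is the local ring of a normal model of $X$ at the generic point of a component of its special fibre \cite[Theorem 8.3.26]{Liu}. Let $\pi$ be a uniformiser, and let $K^h$ and $K^\sh$ be the fraction fields of the henselisation $\O^h$ and the strict henselisation $\O^\sh$.

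By a \emph{chart} we mean a regular affine scheme $U$, \'etale over this model, with the following properties:
\begin{itemize}
\item its reduced special fibre $D=\{\pi=0\}$ is regular and integral, and dominates the given component;
\item there are functions $z_1,\dots,z_d$ such that $d\pi,dz_1,\dots,dz_d$ is a basis of $\Omega^1_U$.
\end{itemize}
Any finite amount of data over $\O^\sh$ or $K^\sh$ is defined on a chart or on its generic fibre.

Let $y\in D$ be a closed point with residue field $\F'$. After subtracting constants from the $z_i$, the completed local ring at $y$ is $\F'[[\pi,z_1,\dots,z_d]]$. An \emph{arc} at $y$ is a substitution $\gamma$ of the form $\pi\mapsto s$, $z_i\mapsto\gamma_i(s)\in s\F'[[s]]$. It gives a point of $X$ over the finite extension $\F'((s))$ of $k$. Since $\alpha\in N$, we have $\gamma^*\alpha=0$ for every arc.

\begin{lemma}\label{lem:wild}
The image of $\alpha$ in $\Br(K^\sh)$ is zero.
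\end{lemma}
\begin{proof}
Suppose not. The group $\Br(K^\sh)$ is $p$-primary. After replacing $\alpha$ by a multiple, we may therefore assume that its image has order $p$, and so equals some $[\omega]$. Let $\Omega^\bullet(\log)$ be the complex of forms over $\O^\sh$ with logarithmic poles along $\pi=0$. Choose $\omega\in\pi^{-m}\Omega^1(\log)$ with $m\geq0$ minimal.

The module $\Omega^1(\log)$ is additively generated by forms $a\dlog b$ with $a\in\O^\sh$. Every such $a$ equals $c^p-c$ for some $c$, so these forms have trivial class. Hence $m\geq1$.

We claim that $d\omega\notin\pi^{-m+1}\Omega^2(\log)$. Otherwise the leading term of $\omega$ is a cocycle in the complex $\pi^{-m}\Omega^\bullet(\log)/\pi^{-m+1}\Omega^\bullet(\log)$, whose differential is $d-m\dlog\pi\wedge$.
\begin{itemize}
\item If $p\nmid m$, this complex is acyclic. So subtracting an exact form from $\omega$ lowers $m$.
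\item If $p\mid m$, the Cartier isomorphism for the residue field shows that the leading term is a sum of an exact form and of terms $(\pi^{-m/p}a)^p\dlog b$ with $a\in\O^\sh$. Replacing each such term by $\pi^{-m/p}a\dlog b$ again lowers $m$.
\end{itemize}
Both contradict minimality, which proves the claim.

Now choose a chart $U$ on which $\pi^m\omega$ is a logarithmic form, and on whose generic fibre $\alpha=[\omega]$. Write
\[
\pi^m d\omega=\sum_i a_i\,dz_i\wedge\dlog\pi+\sum_{i<j}b_{ij}\,dz_i\wedge dz_j .
\]
By the claim, the coefficients do not all vanish on $D$. By \eqref{eq:schmid}, it suffices to find an arc with $\Tr\Res\gamma^*\omega\neq0$.

\emph{Case 1: some $a_i$, say $a_1$, does not vanish on $D$.} Pick $y$ with $a_1(y)\neq0$. For $u\in\F'$ let $\gamma_u$ be the arc with $z_1=us^m$ and all other $z_i=0$. Set the other variables to zero, and expand $\omega$ in terms
\[
\pi^ez_1^i(\lambda\dlog\pi+\mu\dlog z_1),\qquad e\geq-m,
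\]
where $\mu=0$ if $i=0$. Among the terms with $i\geq1$, only $(e,i)=(-m,1)$ has a residue along $\gamma_u$. This residue is $u(\lambda+m\mu)$. Differentiating the same term shows that $\lambda+m\mu=a_1(y)$. Therefore
\[
\Res\gamma_u^*\omega-\Res\gamma_0^*\omega=u\,a_1(y),
\]
which has nonzero trace for a suitable $u$.

\emph{Case 2: all $a_i$ vanish on $D$.} After renumbering, pick $y$ with $b_{12}(y)\neq0$. The leading term of the identity $d(d\omega)=0$ gives $mb_{12}=0$ on $D$. So $p\mid m$, and in particular $m\geq2$.

Let $\gamma_{u,v}$ be the arc with $z_1=us^{m-1}$, $z_2=vs$ and all other $z_i=0$. Set the other variables to zero, and expand $\omega$ in terms
\[
\pi^ez_1^iz_2^j(\lambda\dlog\pi+\mu_1\dlog z_1+\mu_2\dlog z_2),\qquad e\geq-m.
\]
Take the alternating sum of the residues along $\gamma_{u,v},\gamma_{u,0},\gamma_{0,v},\gamma_{0,0}$. Only terms with $i,j\geq1$ and $e+(m-1)i+j=0$ contribute, and this forces $(e,i,j)=(-m,1,1)$. So the alternating sum is $uv(\lambda-\mu_1+\mu_2)$.

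Differentiating this term shows that $\mu_2-\mu_1=b_{12}(y)$, and that $\lambda$ is the coefficient of $z_2$ in $a_1|_D$, which is zero. The alternating sum is thus $uv\,b_{12}(y)$, and has nonzero trace for suitable $u,v$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmA}]
By Lemma \ref{lem:wild} and Witt's decomposition of $\Br(K^\sh/K^h)$, we can write $\alpha=\beta+(\chi,\pi)$ over $K^h$. Here $\beta\in\Br(\O^h)$, and $\chi\in H^1(\O^h,\Q/\Z)=H^1(\kappa,\Q/\Z)$.

Spread this identity out to a chart such that $D$ has function field $\kappa$. Along any arc at $y\in D$, the class $\beta$ vanishes and $(\chi,\pi)$ has invariant $\pm\chi(\mathrm{Frob}_y)$. Hence $\chi$ kills every Frobenius element, and $\chi=0$ by Chebotarev's theorem. So $\alpha$ comes from $\Br(\O^h)$. By excision it lies in $\Br(\O)$.
\end{proof}

\section{Detecting Brauer Classes on Curves}\label{sec:curves}

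For $d=1$, Theorem \ref{thmB} follows from Theorems \ref{thm:curves} and \ref{thmA}. We therefore assume $d\geq2$. For a curve $C\subset X$, write
\[
N_C:=\ker(\Br(X)\to\Br(C)).
\]
Our aim is to choose $C$ so that the image of $N_C$ in $\Br(X)/N$ is Artinian.

\subsection{Preliminary Calculations}

Put $\tau=[t]\in W_n(R)$. The ring $W_n(R)$ is Noetherian, and $W_n(R)/\tau^m$ is finite for every $m$. For a finitely generated $W_n(R)$-module $\Lambda$, write $\bar\Lambda$ for the cokernel of $\Lambda\to\Lambda[1/\tau]$.

\begin{lemma}\label{lem:contraction}
Let $\Lambda,\Lambda'$ be finitely generated $W_n(R)$-modules, and let $\varphi,\psi:\Lambda\to\Lambda'$ be additive maps satisfying \eqref{eq:semilinear}.
\begin{enumerate}
\item If $\varphi[1/\tau]$ is injective, then $\varphi-\psi:\bar\Lambda\to\bar\Lambda'$ has finite kernel.
\item If $\varphi[1/\tau]$ is bijective, then $\varphi-\psi:\bar\Lambda\to\bar\Lambda'$ has finite cokernel.
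\end{enumerate}
\end{lemma}
\begin{proof}
We may replace $\Lambda$ and $\Lambda'$ by their images after inverting $\tau$. For $m\geq0$, put $\Lambda_m=\tau^{-m}\Lambda$ and $\Lambda'_m=\tau^{-m}\Lambda'$. Since $\sigma(\tau)=\tau^p$, we have
\[
\psi(\Lambda_m)\subset\Lambda'_{\lceil m/p\rceil}.
\]
As $\varphi[1/\tau]$ is injective, the preimage of $\Lambda'$ in $\Lambda[1/\tau]$ is finitely generated. So it lies in some $\Lambda_c$, and then $\varphi^{-1}(\Lambda'_m)\subset\Lambda_{m+c}$ for all $m$.

(1) Suppose $x\in\Lambda_m$ and $(\varphi-\psi)x\in\Lambda'$. Then $\varphi x\in\Lambda'_{\lceil m/p\rceil}$, so $x\in\Lambda_{\lceil m/p\rceil+c}$. This index is smaller than $m$ whenever $m>2c+1$. Hence the kernel lies in the finite group $\Lambda_{2c+1}/\Lambda$.

(2) Let $y\in\Lambda'_m$, and put $x=\varphi^{-1}y\in\Lambda_{m+c}$. Then
\[
y-(\varphi-\psi)x=\psi x\in\Lambda'_{\lceil(m+c)/p\rceil}.
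\]
This index is smaller than $m$ whenever $m>c+1$. Hence the finite group $\Lambda'_{c+1}/\Lambda'$ surjects onto the cokernel.
\end{proof}

\begin{lemma}\label{lem:twoforms}
There are finitely many distinct separable closed points $x_i\in X$, with tangent directions $v_i$, such that the restriction map
\[
H^0(X,\Omega^2_X)\to H^0(C,\Omega^2_C)
\]
is injective for every smooth curve $C\subset X$ through the $x_i$ with tangents $v_i$.
\end{lemma}
\begin{proof}
Let $x$ be a separable closed point with residue field $L$. Then $\Omega^1_L=L\,dt$, so the map $\Omega^1_X\otimes L\to\Omega^1_L$ defines an absolute tangent vector $\xi_x$ at $x$. Suppose $C$ passes through $x$ and is tangent to $v\in\Hom(\Omega^1_{X/k}\otimes L,L)$. Then both $\xi_x$ and $v$ factor through $\Omega^1_C\otimes L$. So a $2$-form $\omega$ with $\omega|_C=0$ satisfies $\omega(\xi_x,v)=0$.

The space $H^0(X,\Omega^2_X)$ is finite-dimensional over $k$. It therefore suffices to show that, for $\omega\neq0$ and any dense open $U\subset X$, there are $x\in U$ and $v$ with $\omega(\xi_x,v)\neq0$.

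Shrink $U$ so that it has \'etale coordinates $z:U\to\A^d_k$, and write
\[
\omega=\sum_j a_j\,dt\wedge dz_j+\sum_{i<j}b_{ij}\,dz_i\wedge dz_j,\qquad b_{ji}=-b_{ij},\quad b_{ii}=0.
\]
With a prime denoting $d/dt$, we have
\[
\omega(\xi_x,\partial/\partial z_j)=a_j(x)+\sum_ib_{ij}(x)\,z_i(x)'.
\]
It is thus enough to show that the pairs $(x,z(x)')$ are Zariski dense in $U\times\A^d$.

For $u,w\in k^d$, the vector $u^p+tw^p$ has derivative $w^p$, where powers are taken coordinatewise. The morphism $(u,w)\mapsto(u^p+tw^p,w^p)$ is dominant, so these pairs are dense in $\A^d\times\A^d$. Their preimages under the \'etale map $U\times\A^d\to\A^d\times\A^d$ are separable points of the required form, and are dense.
\end{proof}

\subsection{Classes of Bounded $p$-Power Order}

The following is the key step. The model $\cX$ in its proof is arbitrary.

\begin{proposition}\label{prop:key}
Let $C\subset X$ be a smooth projective integral curve such that $H^0(X,\Omega^2_X)\to H^0(C,\Omega^2_C)$ is injective. Then, for every $n\geq1$, the image of $N_C[p^n]$ in $\Br(X)/N$ is finite.
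\end{proposition}
\begin{proof}
Let $\cX$ be any projective flat model of $X$ over $R$. Resolving the closure of $C$ \cite{Lip} gives a regular proper model $\cC$ of $C$ with a map $\cC\to\cX$. For $\cT\in\{\cX,\cC\}$, define the complex of polar parts
\[
P(\cT):=\cofib(K(\cT)\to K(\cT_k)),
\]
and put $P(\cX,\cC):=\fib(P(\cX)\to P(\cC))$.

\emph{Step 1: reduction to the finiteness of $H^1P(\cX,\cC)$.} Let $H\subset H^1K(X)$ be the preimage of $N_C[p^n]$ under \eqref{eq:kummer}. The restriction to $C$ of an element of $H$ comes from $\Pic(C)$. Since $\cC$ is regular, it comes from $\Pic(\cC)$, and hence from $H^1K(\cC)$. So $H$ maps to zero in $H^1P(\cC)$. The image of $H$ in $H^1P(\cX)$ therefore lies in the image of $H^1P(\cX,\cC)$.

An element of $H$ that dies in $H^1P(\cX)$ comes from $H^1K(\cX)$. Every closed point of $X$, with residue field $L$, extends to a map $\Spec\O_L\to\cX$. The value of our element at this point thus comes from $H^1K(\O_L)$. By \eqref{eq:kummer} and $\Br(\O_L)=0$, this value is zero in $\Br(L)$. So the Brauer class of the element lies in $N$. It remains to prove that $H^1P(\cX,\cC)$ is finite.

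\emph{Step 2: the map $\varphi$ on the generic fibre.} Put
\[
M:=\fib\big(\RG(\cX,A_\cX)\to\RG(\cC,A_\cC)\big),\qquad
M':=\fib\big(\RG(\cX,B_\cX)\to\RG(\cC,B_\cC)\big).
\]
By Section \ref{sec:dRW}, these complexes have finitely generated cohomology over $W_n(R)$.

For $T\in\{X,C\}$, let $\mathcal E_T$ be the cokernel of $\varphi:A_T\to B_T$. By \eqref{eq:coker}, $\varphi$ is injective and $\mathcal E_T$ embeds functorially in $\Omega^2_T$. Hence
\[
\cofib\big(\varphi:M[1/\tau]\to M'[1/\tau]\big)\simeq\fib\big(\RG(X,\mathcal E_X)\to\RG(C,\mathcal E_C)\big).
\]
By the hypothesis on $C$, the right hand side has no cohomology in degrees $\leq0$. Therefore $\varphi[1/\tau]$ is bijective on $H^0$ and injective on $H^1$.

\emph{Step 3: polar parts.} Put $\widetilde M=\cofib(M\to M[1/\tau])$, and define $\widetilde M'$ in the same way. Then $P(\cX,\cC)$ is the fibre of $\varphi-\psi:\widetilde M\to\widetilde M'$. So $H^1P(\cX,\cC)$ is an extension of the kernel of $\varphi-\psi$ on $H^1$ by its cokernel on $H^0$.

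There are exact sequences
\[
0\to\overline{H^i(M)}\to H^i(\widetilde M)\to H^{i+1}(M)[\tau^\infty]\to0,
\]
and likewise for $M'$, compatible with $\varphi$ and $\psi$. Their last terms are finitely generated and killed by a power of $\tau$, hence finite. By Step 2, Lemma \ref{lem:contraction}(1) applies for $i=1$, and Lemma \ref{lem:contraction}(2) applies for $i=0$. The snake lemma now shows that the kernel and cokernel above are finite.
\end{proof}

\subsection{Classes of Arbitrary Order}

We use one fact about the geometric Brauer group. For a smooth projective variety over an algebraically closed field of characteristic $p$, the group $\Br\{p\}$ is the direct sum of $(\Q_p/\Z_p)^a$, with $a$ finite, and a group of finite exponent. This follows from the structure of $H^2_\fl(-,\Z_p(1))$ and $H^3_\fl(-,\Z_p(1))$ \cite[IV.3.3]{IR}; see also \cite[Appendix]{Sko}.

\begin{lemma}\label{lem:exponent}
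Let $C\subset X$ be a smooth geometrically integral complete intersection of ample divisors. Then $p^nN_C\{p\}$ is Artinian for some $n$.
\end{lemma}
\begin{proof}
Let $N_1$ be the kernel of $N_C\to\Br(X_{\bar k})$. We first show that $N_1$ has finite exponent.

An element $\alpha\in N_1$ dies over a finite extension of $k$. By the fppf Leray spectral sequence it gives a class $c(\alpha)\in H^1_\fl(k,\Pic_{X/k})$, which vanishes only if $\alpha\in\Br_0(X)$. The image of $c(\alpha)$ in $H^1_\fl(k,\Pic_{C/k})$ is zero.

Let $\mathcal P=(\Pic^0_{X/k})_{\mathrm{red}}$, which is an abelian variety \cite[Section 3]{Gro}. The quotient $\Pic_{X/k}/\mathcal P$ is an extension of a finitely generated \'etale group by a finite group scheme. Its $H^1_\fl$ is therefore killed by some $m_1\geq1$. So $m_1c(\alpha)$ comes from a class $\beta\in H^1(k,\mathcal P)$.

Let $J$ be the Jacobian of $C$. The kernel of $H^1(k,J)\to H^1(k,\Pic_{C/k})$ is finite cyclic, say of order $m_2$. The map $\mathcal P\to J$ has finite kernel by the weak Lefschetz theorem. By Poincar\'e reducibility, its composite with some map $J\to\mathcal P$ is multiplication by an integer $m_3\geq1$. Hence $m_2m_3\beta=0$, and $m_1m_2m_3\alpha$ is a constant class vanishing on $C$. Such a class is killed by the degree of any closed point of $C$. So $N_1$ has finite exponent.

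Choose $b$ such that $p^b\Br(X_{\bar k})\{p\}$ is Artinian and $p^bN_1\{p\}=0$. Then $p^{2b}N_C\{p\}$ is a quotient of the image of $p^bN_C\{p\}$ in $\Br(X_{\bar k})$, and so is Artinian.
\end{proof}

The prime-to-$p$ part is handled as in \cite{CTS}, after an alteration.

\begin{lemma}\label{lem:tame}
There is a finite set $S$ of separable closed points of $X$ such that every class in $\Br(X)\{p'\}$ vanishing on $S$ lies in $N$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:moving}, it suffices to find such a set without the separability condition. By \cite[Theorem 6.5]{dJ}, there is an alteration $f:X'\to X$ such that $X'$ has a strictly semistable projective model $\cX'$ over the ring of integers of a finite extension $k'$ of $k$. Let $Y_i$ be the connected components of the smooth locus of its special fibre.

A class $\alpha'\in\Br(X')\{p'\}$ has residues $\chi_i\in H^1(Y_i,\Q/\Z)\{p'\}$. Each closed point $y\in Y_i$ lifts to a point of $X'$ over the unramified extension of $k'$ with residue field that of $y$. The invariant of $\alpha'$ at this lift is $\pm\chi_i(\mathrm{Frob}_y)$.

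By \cite[Theorem 1]{KL}, the maximal abelian prime-to-$p$ quotient of $\pi_1(Y_i)$ is an extension of $\prod_{\ell\neq p}\Z_\ell$ by a finite group. By Chebotarev's theorem, it is topologically generated by finitely many Frobenius elements. So there is a finite set $S'\subset X'$ such that any $\alpha'$ vanishing on $S'$ has all $\chi_i=0$. By purity such a class lies in $\Br(\cX')$, and vanishes at every closed point.

Now suppose $\alpha\in\Br(X)\{p'\}$ vanishes on $f(S')$. Then $f^*\alpha$ vanishes at every closed point. Hence $(\deg f)\alpha$ vanishes at every closed point of a dense open over which $f$ is finite flat. By Lemma \ref{lem:moving}, $(\deg f)\alpha\in N$. So the $\ell$-primary part of $\alpha$ lies in $N$ for all $\ell\nmid\deg f$.

For each of the finitely many remaining primes $\ell\neq p$, the group $H^2(X,\mu_\ell)$ is finite, so $\Br(X)\{\ell\}$ is Artinian. Its subgroup $N\{\ell\}$ is therefore cut out by finitely many closed points. Add these points to $f(S')$.
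\end{proof}

\subsection{General Case}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Theorem \ref{thmA}, $Q(X)=\Br(X)/(N+\Br_0(X))$. Let $C\subset X$ be a smooth projective geometrically integral curve. By Theorem \ref{thm:curves}, classes in $N$ become constant on $C$. So there is a restriction map
\[
Q(X)\to\Br(C)/\Br_0(C).
\]
Its kernel, which we denote by $Q_C$, is the image of $N_C$ in $Q(X)$.

By Lemma \ref{lem:bertini}, choose a complete intersection curve $C_1$ that contains the set $S$ of Lemma \ref{lem:tame} and the tangent directions of Lemma \ref{lem:twoforms}. Then $N_{C_1}\{p'\}\subset N$. Take $n$ as in Lemma \ref{lem:exponent}. The group
\[
N_{C_1}\{p\}/N_{C_1}[p^n]\cong p^nN_{C_1}\{p\}
\]
is Artinian. By Proposition \ref{prop:key}, $N_{C_1}[p^n]$ has finite image in $Q(X)$. Therefore $Q_{C_1}$ is Artinian.

Next we show that the intersection of all the $Q_C$ is zero. Suppose $\alpha\in\Br(X)$ is orthogonal to $A_0(X)$. Then $\langle-,\alpha\rangle$ factors through the degree. Since $\Q/\Z$ is divisible, it agrees with the character of a constant class, so $\alpha\in N+\Br_0(X)$. Thus every nonzero element of $Q(X)$ pairs nontrivially with some $z\in A_0(X)$. By Lemmas \ref{lem:moving} and \ref{lem:bertini}, we can represent $z$ by a cycle on a smooth geometrically integral curve $C$. The element then does not lie in $Q_C$.

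Since $Q_{C_1}$ is Artinian, there are finitely many curves with $Q_{C_1}\cap\dots\cap Q_{C_r}=0$. This is the first assertion. Applying the exact functor $\Hom(-,\Q/\Z)$ and Theorem \ref{thm:curves} gives a surjection
\[
\bigoplus_{j=1}^rA_0(C_j)\to\Hom(Q(X),\Q/\Z).
\]
It factors through $A_0(X)$, which proves the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
We have $\Br(\cX)\subset N=\Br_\nr(X)$. The local rings of $\cX$ at the generic points of its special fibre are divisorial, so purity gives $\Br_\nr(X)\subset\Br(\cX)$. Now apply Theorems \ref{thmA} and \ref{thmB}.
\end{proof}

\section{The Albanese Map}\label{sec:alb}

\subsection{The Cokernel}

The Albanese variety $\Alb_X$ is the dual of $(\Pic^0_{X/k})_{\mathrm{red}}$, and its formation commutes with field extensions \cite[Section 3]{Gro}. We use Igusa's theorem \cite{Igu} that, over $\bar k$, pullback along the Albanese morphism is injective on invariant $1$-forms.

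\begin{proof}[Proof of Theorem \ref{thmD}]
By Igusa's theorem, the images of the tangent spaces of $X_{\bar k}$, translated to the origin, span the Lie algebra of $\Alb_{X,\bar k}$. Separable points are dense. So there are a finite separable extension $L/k$ and points $x_1,\dots,x_m\in X(L)$ whose tangent spaces already span.

The morphism
\[
X_L^m\to\Alb_{X,L},\qquad (y_i)\mapsto\alb\Big(\sum_i[y_i]-[x_i]\Big),
\]
is then smooth at $(x_i)$. By the implicit function theorem, the image of $A_0(X_L)$ in $\Alb_X(L)$ is an open subgroup.

Since $L/k$ is separable, the norm morphism from the Weil restriction of $\Alb_{X,L}$ to $\Alb_X$ is smooth. So the norm $\Alb_X(L)\to\Alb_X(k)$ is open. It is compatible with pushforward of zero-cycles. Hence $\alb(A_0(X))$ is an open subgroup of the compact group $\Alb_X(k)$, and has finite index.
\end{proof}

\subsection{The Kernel}

Let $E$ and $X=(E\times E)_k$ be as in Theorem \ref{thmE}. Define commuting idempotent endomorphisms of $X$ by $e_1(x,y)=(x,0)$ and $e_2(x,y)=(0,y)$. Put $\varepsilon=(1-e_1)(1-e_2)$, acting on $\CH_0(X)$ by pushforward and on $\Br(X)$ by pullback. Since $A_0(E_k)=E(k)$, we have $T(X)=\varepsilon\CH_0(X)$.

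The next lemma is a form of the known fact that the Albanese kernel of a supersingular abelian variety is torsion; compare \cite{Fak}.

\begin{lemma}\label{lem:torsion}
The group $T(X)$ has finite exponent.
\end{lemma}
\begin{proof}
By restriction and pushforward, we may enlarge $\F$ and assume that $E_\F$ has two endomorphisms $f,g$ that do not commute. The group $T(X)$ is generated by pushforwards of the cycles
\[
z(a,b):=\varepsilon[(a,b)]=([a]-[0])\times([b]-[0])\in\CH_0(X_L),
\]
where $L/k$ is finite and $a,b\in E(L)$. The symbol $z$ is bilinear.

Let $h$ be an endomorphism of $E_\F$. Push the relation $[a+b]-[a]-[b]+[0]=0$ forward along the graph of $h$, and apply $\varepsilon$. This gives $z(a,hb)+z(b,ha)=0$. Taking $h=1$ shows that $z$ is antisymmetric, so $z(a,hb)=z(ha,b)$ for all $h$. Therefore
\[
z(a,fgb)=z(fa,gb)=z(gfa,b)=z(a,gfb).
\]
So the isogeny $\delta=fg-gf$ satisfies $z(a,\delta b)=0$. Replacing $b$ by its image under the dual isogeny shows that $\deg\delta$ kills every $z(a,b)$.
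\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
The Frobenius isogeny $E\to E$ has kernel $\alpha_p$. It defines a class $\xi\in H^1_\fl(E,\alpha_p)$ that is trivial at the origin. Fix a Cartier self-duality $\alpha_p\times\alpha_p\to\mu_p$. For $a\in k$, acting on $\alpha_p$ by scalar multiplication, let $\beta_a\in\Br(X)[p]$ be the image of
\[
(a\cdot\mathrm{pr}_1^*\xi)\cup\mathrm{pr}_2^*\xi\in H^2_\fl(X,\mu_p).
\]
The map $a\mapsto\beta_a$ is additive. Also $e_1^*\beta_a=e_2^*\beta_a=0$, so $\varepsilon\beta_a=\beta_a$.

We have $H^1_\fl(k,\alpha_p)=k/k^p$, and the scalar $a$ acts on this group as multiplication by $a^p$. By Lang's theorem $H^1(R,E)=0$. So evaluation of $\xi$ maps $E(k)=E(R)$ onto $H^1_\fl(R,\alpha_p)=R/R^p$. By local flat duality \cite[III.6.10, III.7.2]{Mil}, this subgroup is its own exact annihilator under the cup product.

It follows that $\beta_a$ vanishes on $X(k)$ if and only if $a^pR\subset R+k^p$. If $a\notin R$, then $a^pt$ has negative valuation prime to $p$, so it does not lie in $R+k^p$. Thus $\beta_a$ pairs nontrivially with $\varepsilon\CH_0(X)=T(X)$ whenever $a\notin R$.

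Taking $a\in t^{-1}\F[t^{-1}]$ gives infinitely many distinct characters of $T(X)$ killed by $p$. So $T(X)/p$ is infinite. By Lemma \ref{lem:torsion}, $T(X)[p]$ is then infinite as well.

Finally, $e_1^*$ and $e_2^*$ preserve $N$ and $\Br_0(X)$. So $\varepsilon Q(X)$ is a direct summand of $Q(X)$. We saw in the proof of Theorem \ref{thmB} that $Q(X)$ embeds in $\Hom(A_0(X),\Q/\Z)$. Hence $\varepsilon Q(X)$ embeds in $\Hom(T(X),\Q/\Z)$, and has finite exponent. Its $p$-torsion is infinite, as it contains the classes $\beta_a$ above. A group of finite exponent with infinite $p$-torsion is infinite modulo $p$. Therefore $Q(X)/p$ is infinite.
\end{proof}

\end{document}
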